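\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{proposition}[thrm]{Proposition}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wh}{\operatorname{wh}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\z}{\mathfrak z}
\newcommand{\s}{\mathfrak s}
\newcommand{\kk}{\mathsf k}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\EE}{\mathcal E}

\title{Degenerate principal series and the cohomological Sarnak--Xue conjecture for orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an anisotropic special orthogonal group in at least five variables over a totally real field. We prove the Sarnak--Xue multiplicity bound for all cohomological representations of $G$, at levels prime to a fixed finite set of places. For the associated hyperbolic $d$-manifolds we obtain $b_i\ll\vol^{2i/d+\epsilon}$ for all $i<(d-1)/2$. The main step is a uniform bound for spaces of fixed vectors in representations of $p$-adic orthogonal groups, obtained from the Aubert involution and a study of Jacquet modules under restriction.
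\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{\textit{MSC2020:} primary 11F70; secondary 22E50, 11F75}
\footnotetext{\textit{Keywords:} Aubert involution, degenerate principal series, Sarnak--Xue conjecture, growth of Betti numbers}}

\section{Introduction}

Let $\kk$ be a totally real number field and let $V$ be an anisotropic quadratic space over $\kk$ of dimension $n\geq5$. Put $G=SO(V)$ and assume that $G_\infty=G(\kk\otimes\mathbb R)$ is not compact. Let $\Gamma(\n)$ be the principal congruence subgroup of level $\n$, let $\vol(\n)$ be its covolume, and let $m(\pi_\infty,\n)$ be the multiplicity of an irreducible unitary representation $\pi_\infty$ in $L^2(\Gamma(\n)\backslash G_\infty)$. Sarnak and Xue \cite{SX} conjectured that
\begin{equation}\label{sx}
m(\pi_\infty,\n)\ll_\epsilon\vol(\n)^{2/p(\pi_\infty)+\epsilon},
\end{equation}
where $p(\pi_\infty)$ is the infimum of those $p\geq2$ for which the $K$-finite matrix coefficients of $\pi_\infty$ lie in $L^p$. Our aim is to prove (\ref{sx}) for every cohomological $\pi_\infty$ and all $\n$ prime to a fixed finite set of places. For hyperbolic manifolds of dimension $d$, the conjecture bounds the $i$-th Betti number by $\vol(\n)^{2i/(d-1)+\epsilon}$ when $i<(d-1)/2$. In this whole range we obtain the smaller exponent $2i/d$ suggested by the work of Cossutta and Marshall \cite{CM}.

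For unitary groups, bounds of this kind are due to Marshall and Shin \cite{MS} in signature $(n,1)$ and to Dalal and Gerbelli-Gauthier \cite{DG} at split levels. Forms of $SO(5)$ were treated by Evra, Gerbelli-Gauthier and Gustafsson \cite{EGG}. For larger orthogonal groups, the results known to us concern the low degrees in which cohomology comes from theta lifting \cite{BMM, CM}. For hyperbolic manifolds this means $i<d/3$.

As in \cite{EGG, MS}, we count Arthur parameters and estimate the fixed vectors in each local packet. The difficulty is local. Every irreducible representation $\pi$ of a $p$-adic orthogonal group in $n$ variables is a subquotient of an induced representation
\begin{equation}\label{dps}
\zeta(\Delta_1)\times\cdots\times\zeta(\Delta_s)\rtimes\widehat\delta,
\end{equation}
where the $\zeta(\Delta_i)$ are Zelevinsky segment representations and $\widehat\delta$ is the Aubert dual of a discrete series. We call (\ref{dps}) a degenerate principal series. Its segments and the Jordan blocks of $\delta$ define a partition $\lambda$ of $2\lfloor n/2\rfloor$ (see Section 2). Put
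\begin{equation}\label{exp}
t_k(\lambda)=\sum_i\max(\lambda_i-k,0),\qquad
e(\lambda)=\Big\lfloor\frac{(n-1)^2}4\Big\rfloor-\sum_{k\geq1}\Big\lceil\frac{t_k(\lambda)}2\Big\rceil .
\end{equation}
For unramified groups and large $p$ we show that
\begin{equation}\label{loc}
\dim\pi^{K(\ell)}\leq C\ell^{C}q^{\ell e(\lambda)},
\end{equation}
where $K(\ell)$ is the principal congruence subgroup, $q$ is the order of the residue field, and $C$ depends only on $n$. For general linear groups, uniform bounds of this type are found in \cite{MS, DGM}. The exponent in (\ref{loc}) is the one predicted by the wavefront upper bound conjecture \cite{CK, HLLS}. For a single representation of a split group it follows from the work of Atobe and Ciubotaru \cite{AC}, with a constant depending on the representation and on the field. The global problem requires uniformity in both.

Our starting point is the method of Kim, Liu and Mati\'c \cite{KLM}, who pass from degenerate to generalized principal series by the Aubert involution and then remove cuspidal representations from Jacquet modules one at a time. In this way we find chains of lengths $\lambda_i$ in every cuspidal Jacquet module of $\pi$. We prove that restriction to an orthogonal group in $n-1$ variables shortens each chain by at most one. This fixes a large part of the cuspidal support of every subquotient of the restriction, and (\ref{loc}) follows by counting the remaining possibilities along a Gelfand--Tsetlin chain of subgroups. The filtrations and auxiliary cuspidal representations that we use are familiar from the Gan--Gross--Prasad problem \cite{GGP, MW2, Ch}.

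We use Arthur's classification for quasi-split groups \cite{Ar, AGIKMS} and the stable trace formula. Our results therefore share the dependence of these works on the weighted fundamental lemmas.

The paper is arranged as follows. Section 2 contains preliminaries. Cuspidal subquotients of restrictions are studied in Section 3, and arbitrary ones in Section 4. The bound (\ref{loc}) is proved in Section 5, and the global results in Section 6.

\section{Preliminaries}

Until Section 6, $F$ is a finite extension of $\mathbb Q_p$. For a non-degenerate quadratic space $V$ over $F$ we put $G(V)=O(V)$ and $n^*(V)=2\lfloor\dim V/2\rfloor$. Parabolic subgroups are the stabilizers of flags of isotropic subspaces, and cuspidality refers to these. With this convention the Bernstein decomposition, the Bernstein centre and the Plancherel formula pass from $SO(V)$ to $G(V)$.

We write $\times$ and $\rtimes$ for normalized induction, $r_M$ for the normalized Jacquet functor, and $r_d$ when $M=GL(d,F)\times G(V_1)$. Let $\nu=|\det|$. To a segment $\Delta=[\tau,\nu^k\tau]$ of cuspidal representations are attached the essentially square-integrable representation $\delta(\Delta)$ and the irreducible subrepresentation $\zeta(\Delta)$ of $\tau\times\cdots\times\nu^k\tau$. The latter is generic only if $k=0$. The dimension $\wh(\cdot)$ of the space of Whittaker functionals is multiplicative under $\times$. For cuspidal $\tau$ and $\pi$ of finite length, $\Jac_\tau\pi$ is the sum of the irreducible $\pi_1$ with $\tau\otimes\pi_1\leq r_d(\pi)$.

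A \emph{word} is an irreducible cuspidal representation $w=(\tau_1,\ldots,\tau_m;\pi_0)$ of a standard Levi subgroup $M$. The $\tau_i$ are its \emph{letters}, and $I(w)=\tau_1\times\cdots\times\tau_m\rtimes\pi_0$. We call $w$ a word of a smooth representation $\Pi$ if it is a subquotient of $r_M(\Pi)$. An irreducible cuspidal subquotient of a finitely generated representation is also a quotient. Hence $w$ is a word of an irreducible $\pi$ if and only if $\pi\hookrightarrow I(w)$, and the words of $\Pi$ are those of its irreducible subquotients. In a word of $\Pi$ we may therefore exchange $\tau_i$ and $\tau_{i+1}$ if $\tau_i\times\tau_{i+1}$ is irreducible, and replace $\tau_m$ by $\widetilde\tau_m$ if $\tau_m\rtimes\pi_0$ is irreducible.

We recall three known results.

\begin{thrm}[\cite{Au, Ja}]\label{aub}
The Aubert involution $\pi\mapsto\widehat\pi$ preserves irreducibility, commutes with induction in the Grothendieck group, and exchanges $\delta(\Delta)$ with $\zeta(\Delta)$. The words of $\widehat\pi$ are obtained from those of $\pi$ by replacing every letter by its contragredient.
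\end{thrm}

We regard the $L$-parameter of $\pi$ as a self-contragredient multisegment $\m(\pi)$ of degree $n^*(V)$.

\begin{thrm}[\cite{Ar, M3, Xu}]\label{moe}
Suppose that $SO(V)$ is quasi-split.
\begin{enumerate}[(i)]
\item Let $\pi_0$ and $\rho$ be cuspidal, with $\rho$ unitary. If $\rho\not\cong\widetilde\rho$, then $\nu^x\rho\rtimes\pi_0$ is irreducible for all real $x$. Otherwise it reduces exactly for $x=\pm\alpha_\rho(\pi_0)$, where $\alpha_\rho(\pi_0)\in\frac12\mathbb Z_{\geq0}$. The support of $\m(\pi_0)$ consists of the $\nu^x\rho$ with $\rho\cong\widetilde\rho$ and $x\in\alpha_\rho(\pi_0)+\mathbb Z$, with multiplicities $\max(\alpha_\rho(\pi_0)-|x|,0)$.
\item Let $\delta$ be a discrete series and $\xi\leq\Jac_\tau\delta$ irreducible. Then $\tau=\nu^x\rho$ with $x>0$ and $[\nu^{-x}\rho,\nu^x\rho]\in\m(\delta)$. Also, $\xi$ is tempered, and $\m(\xi)$ is obtained by removing both ends of this segment.
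\end{enumerate}
\end{thrm}

\begin{proposition}[\cite{MT}]\label{sp}
Let $\xi$ be irreducible, and suppose that all letters of all its words have positive exponent. Then
\[
\xi\hookrightarrow\Big(\prod_\rho\prod_{j=1}^{k_\rho}\delta([\nu^{\alpha_\rho-k_\rho+j}\rho,\nu^{b_{\rho,j}}\rho])\Big)\rtimes\pi_0,
\]
where $\pi_0$ is cuspidal, the $\rho$ are distinct and self-contragredient, the segments are non-empty, and $\alpha_\rho=\alpha_\rho(\pi_0)>k_\rho-1$.
\end{proposition}

From now on all quadratic spaces have quasi-split special orthogonal group. The \emph{double} of a word $(\tau_1,\ldots,\tau_m;\pi_0)$ has entries $\tau_1,\ldots,\tau_m$ in positions $1,\ldots,m$, the whole support of $\m(\pi_0)$, with multiplicities, in position $m+1$, and $\widetilde\tau_m,\ldots,\widetilde\tau_1$ in positions $m+2,\ldots,2m+1$. A \emph{chain} is a sequence of entries $\tau,\nu\tau,\ldots,\nu^k\tau$ with non-decreasing positions. Two consecutive entries $\tau',\nu\tau'$ of a chain form a \emph{link}, with \emph{midpoint} $\nu^{1/2}\tau'$. A word \emph{carries} a multisegment $\m$ if the segments of $\m$ are realized by pairwise disjoint chains in its double. A representation carries $\m$ if all its words do.

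Let $\lambda(\m)$ be the partition to which a segment of $b$ representations of $GL(d,F)$ contributes $d$ parts equal to $b$. The multisegment of (\ref{dps}) is defined to be $\m=\sum_i(\Delta_i+\widetilde\Delta_i)+\m(\delta)$, and its partition is $\lambda(\m)$. By the Langlands classification and Theorem \ref{aub}, every irreducible $\pi$ is a subquotient of some (\ref{dps}) with $\m=\m(\widehat\pi)$.

\begin{lemma}\label{start}
The degenerate principal series (\ref{dps}) carries its multisegment.
\end{lemma}
\begin{proof}
By Theorem \ref{aub}, it suffices to realize $\m$ by disjoint descending chains in the double of each word $(\tau,w_1)$ of $\delta(\Delta_1)\times\cdots\times\delta(\Delta_s)\rtimes\delta$. If there are no letters, this is clear. Otherwise the geometric lemma and Theorem \ref{moe}(ii) show that $w_1$ is a word of an induced representation of the same form. Its multisegment arises from $\m$ by removing $\tau$ from the top of a segment and $\widetilde\tau$ from the bottom of the contragredient segment, which may be the same one. We apply induction to $w_1$, and add the first entry $\tau$ and the last entry $\widetilde\tau$ to the corresponding chains.
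\end{proof}

Fix an anisotropic line $Fe$. Suppose that $V$ is the orthogonal sum of $W$, $Fe$ and $t$ hyperbolic planes. The Bessel descent $D\pi$ of a representation $\pi$ of $G(V)$ is its twisted Jacquet module along the unipotent radical with Levi subgroup $GL(1,F)^t\times G(W\oplus Fe)$, for the Bessel character attached to $e$ \cite{GGP}. It is a smooth representation of $G(W)$, and $D$ is exact. The space $W$ will be clear from the context. For $t=0$, $D$ is restriction, which we denote by $R$. Let $\Gamma_d$ be the compactly induced Gelfand--Graev representation of $GL(d,F)$.

\begin{lemma}\label{filt}
Let $V=W\oplus Fe$, and let $\pi,\pi_1,\tau$ have finite length.
\begin{enumerate}[(1)]
\item $r_d(R\pi)$ has a filtration with top piece $\nu^{1/2}R(r_d\pi)$ and bottom piece $\Gamma_d\otimes D\pi$. The other pieces are induced from $\nu^cD(r_{d-j}\pi)\otimes\Gamma_j$, with $0<j<d$ and $c$ real.
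\item Let $\tau$ be a representation of $GL(d,F)$, $d\geq1$. Then $R(\tau\rtimes\pi_1)$ has a filtration whose bottom piece is a sum of $\wh(\tau)$ copies of a representation depending only on $\pi_1$ and $d$. The other pieces have the form $\nu^c\tau^{(j)}\rtimes\Sigma$, where $0\leq j<d$, $\tau^{(j)}$ is the Bernstein--Zelevinsky derivative, and $\Sigma$ is smooth.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $N_W\subset N_V$ be the unipotent radicals attached to an isotropic $X\subset W$ of dimension $d$. Then $N_W$ is normal, with quotient $\Hom(Fe,X)$. So $\pi_{N_W}$ is a representation of the mirabolic group $GL(X)\ltimes X$, and we take its filtration by derivatives \cite{BZ}. The characters defining the derivatives pull back to Bessel characters, which gives the stated pieces. The top piece is $\pi_{N_V}$, and the two modulus characters differ by $\nu$.

(2) The isotropic $d$-spaces $X\subset V$ contained in $W$ form a closed $G(W)$-orbit, possibly empty, which gives the piece $j=0$. The others form one open orbit. Its stabilizer is $(GL(X\cap W)\times G(V_1))\ltimes N$, where $N$ is the unipotent radical in $G(W)$ attached to $X\cap W$. This group acts on $\tau$ through the mirabolic subgroup of $GL(X)$. The filtration by derivatives and induction in stages give the pieces $j=1,\ldots,d$.
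\end{proof}

A cuspidal $\kappa$ is \emph{auxiliary} if no real twist of it is self-contragredient, and neither $\kappa$ nor $\widetilde\kappa$ is an unramified twist of a cuspidal representation already under consideration. Such $\kappa$ exist in every degree, and we omit $\kappa$ when its degree is zero. If $\kappa_1,\ldots,\kappa_s$ are auxiliary, only the bottom piece in Lemma \ref{filt}(1) meets the Bernstein component of $\kappa_1\times\cdots\times\kappa_s$. Hence
\begin{gather}
w\text{ is a word of }D\pi\iff(\kappa_1,\ldots,\kappa_s,w)\text{ is a word of }R\pi,\label{pad}\\
\Hom(D\pi,\sigma_0)\cong\Hom(R\pi,\kappa\rtimes\sigma_0),\label{padhom}
\end{gather}
where the degrees are dictated by the spaces and $\sigma_0$ is cuspidal.

\begin{lemma}\label{words}
Let $\pi$ have finite length. Then $(\tau,w)$ is a word of $D\pi$ if and only if $w$ is a word of $D\pi$ or of $D(\Jac_{\nu^{-1/2}\tau}\pi)$.
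\end{lemma}
\begin{proof}
By (\ref{pad}) and an exchange of letters, the first condition says that $(\tau,\kappa,w)$ is a word of $R\pi$. The middle pieces in Lemma \ref{filt}(1) have no cuspidal $GL(d,F)$-subquotients. So the condition says that $(\kappa,w)$ is a word of $D\pi$ or of $R(\Jac_{\nu^{-1/2}\tau}\pi)$. We remove $\kappa$ by (\ref{pad}), used with $s=1$ and then $s=2$ in the first alternative.
\end{proof}

\section{Case of a cuspidal subquotient}

Fix an irreducible cuspidal representation $\sigma_0$ of $G(W_0)$, and a space $V$ which is the sum of $W_0$, $Fe$ and hyperbolic planes. Let $\pi$ be a representation of finite length of $G(V_1)$, where $V_1\subseteq V$ is in the Witt tower of $V$. By (\ref{padhom}) and Lemma \ref{filt}(2), there is a number $m_V(\pi)$ such that
\[
\dim\Hom(D(\tau\rtimes\pi),\sigma_0)=\wh(\tau)\,m_V(\pi)
\]
whenever $\tau$ has finite length and $\tau\rtimes\pi$ is a representation of $G(V)$. Since $\sigma_0$ is injective and projective, $m_V$ is additive in exact sequences, and the left-hand side is non-zero exactly when $\sigma_0$ is a word of $D(\tau\rtimes\pi)$. Moreover,
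\begin{equation}\label{her}
m_V(\tau'\rtimes\pi)=\wh(\tau')\,m_V(\pi),\qquad m_V(\pi_0)\leq1\ \text{ for cuspidal }\pi_0.
\end{equation}
The inequality follows from (\ref{padhom}) and the multiplicity one theorem \cite{AGRS}, applied to the irreducible representations $\kappa'\rtimes\pi_0$ and $\kappa\rtimes\sigma_0$.

If $\alpha=\alpha_\rho(\pi_0)>0$, then $\nu^\alpha\rho\rtimes\pi_0$ has two constituents $\delta_\rho$ and $\zeta_\rho$. Their only words are $(\nu^\alpha\rho;\pi_0)$ and $(\nu^{-\alpha}\rho;\pi_0)$, respectively.

\begin{lemma}\label{red}
Suppose that $m_V(\pi_0)>0$ and $\alpha=\alpha_\rho(\pi_0)>0$. Put $\beta=\alpha_\rho(\sigma_0)$.
\begin{enumerate}[(1)]
\item If $\alpha\geq1$, then $\beta=\alpha\pm\frac12$.
\item If $m_V(\zeta_\rho)>0$, then $\beta=\alpha+\frac12$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with an observation. Suppose that $\sigma_0$ is a word of $D(\Jac_\tau\Pi)$, that $\nu^{1/2}\tau\rtimes\sigma_0$ is irreducible, and that $\Jac_{\nu^{-1}\widetilde\tau}\Pi=0$. By Lemma \ref{words}, $(\nu^{1/2}\tau;\sigma_0)$ is a word of $D\Pi$, and hence so is $(\nu^{-1/2}\widetilde\tau;\sigma_0)$. The same lemma then shows that $\sigma_0$ is a word of $D\Pi$.

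Let $V^+$ be the sum of $V$ and $\deg\rho$ hyperbolic planes. Taking $\Pi=\kappa'\times\kappa\rtimes\pi$ and $\tau=\kappa'$, we see that $m_V(\pi)>0$ implies $m_{V^+}(\pi)>0$.

Next let $X$ be $\delta_\rho$ or $\zeta_\rho$, with letter $\tau=\nu^x\rho$, and take $\Pi=\kappa\rtimes X$ on $G(V^+)$. Then $\Jac_\tau\Pi=\kappa\rtimes\pi_0$. The observation gives $m_{V^+}(X)>0$, provided that $x\neq-\frac12$ and $|x+\frac12|\neq\beta$. On the other hand, $m_{V^+}(\delta_\rho)+m_{V^+}(\zeta_\rho)\leq1$ by (\ref{her}). Both statements follow.
\end{proof}

\begin{proposition}\label{cusp}
An irreducible $\pi$ with $m_V(\pi)>0$ has a word with the following property. For every family of disjoint chains in its double, the multiset of midpoints of the links is contained in the support of $\m(\sigma_0)$.
\end{proposition}
\begin{proof}
Let $x$ be the largest exponent of a letter in any word of $\pi$, and suppose that $x\geq0$. Choose a word $w$ of $\pi$ in which a letter $\tau$ of exponent $x$ occurs as early as possible. Suppose that $\tau$ has a predecessor $\tau'$. There is an intertwining map $\tau'\times\tau\to\tau\times\tau'$ whose kernel is zero or $\zeta([\tau',\tau])$. By (\ref{her}), $\pi$ does not lie in the kernel of the induced map on $I(w)$. So the two letters can be exchanged, contrary to the choice of $w$.

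Thus $\tau$ is the first letter, and $\pi\hookrightarrow\tau\rtimes\pi_1$ with $\pi_1$ irreducible and $m_V(\pi_1)>0$. Prefixing $\tau$ to a word of $\pi_1$ gives a word of $\pi$. Repeating this, we obtain a sequence $A$ of letters with non-increasing non-negative exponents, and an irreducible $\pi'$ with $m_V(\pi')>0$ whose words contain only negative exponents. Every word of $\pi'$, prefixed by $A$, is a word of $\pi$.

Proposition \ref{sp} applies to $\widehat{\pi'}$. By Theorem \ref{aub}, $\pi'$ is a subquotient of the degenerate principal series built from the same segments, so (\ref{her}) forces each segment to have one element. Hence $\pi'$ has a word $(B;\pi_0)$, where $B$ is a concatenation of strings
\[
\nu^{-\alpha_\rho+k_\rho-1}\rho,\ \ldots,\ \nu^{-\alpha_\rho}\rho
\]
for distinct $\rho$. Any of these strings can be moved to the end. Since $\pi'$ has no letter of positive exponent, it then embeds in a representation $\tau''\rtimes\zeta_\rho$. So $m_V(\zeta_\rho)>0$ for every $\rho$ occurring in $B$. Also $m_V(\pi_0)>0$.

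We show that $(A,B;\pi_0)$ has the required property. Consider the links with midpoint $\nu^y\rho$, where $\rho$ is unitary and $y\geq0$. The second entry of such a link has positive exponent. It cannot lie in $A$, since $A$ is non-increasing. So it lies in the support of $\m(\pi_0)$ or in $\widetilde B$. In particular, $\rho\cong\widetilde\rho$ and $y+\frac12\in\alpha+\mathbb Z$, with $\alpha,\beta$ as in Lemma \ref{red}.

If $\rho$ occurs in $B$, there are at most $\max(\alpha+\frac12-y,0)$ such entries, and $\beta=\alpha+\frac12$. If not, there are at most $\max(\alpha-\frac12-y,0)$, and $\beta=\alpha\pm\frac12$ when this number is non-zero. In both cases the number of links is at most the multiplicity $\max(\beta-y,0)$ of $\nu^y\rho$ in the support of $\m(\sigma_0)$. For $y<0$ we argue in the same way with the first entries, which lie in $B$ or in the support of $\m(\pi_0)$.
\end{proof}

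\section{Case of an arbitrary subquotient}

Let $\m^\flat$ be obtained from $\m$ by replacing each segment $[\tau,\nu^k\tau]$ by $[\nu^{1/2}\tau,\nu^{k-1/2}\tau]$, which is empty if $k=0$. If $\m$ is self-contragredient, then so is $\m^\flat$. Also, $t_k(\lambda(\m^\flat))=t_{k+1}(\lambda(\m))$.

\begin{thrm}\label{inter}
If an irreducible representation $\pi$ of $G(V)$ carries $\m$, then $R\pi$ carries $\m^\flat$.
\end{thrm}
\begin{proof}
Let $w'=(\tau_1,\ldots,\tau_m;\sigma_0)$ be a word of $R\pi$. We apply Lemma \ref{words} to its letters in turn. This gives a sequence $u=(\nu^{-1/2}\tau_{i_1},\ldots,\nu^{-1/2}\tau_{i_s})$, with $i_1<\cdots<i_s$, and an irreducible $\pi'$, such that $u\otimes\pi'$ occurs in a Jacquet module of $\pi$ and $\sigma_0$ is a word of $D\pi'$. Let $w_0$ be the word of $\pi'$ given by Proposition \ref{cusp}. Then $(u,w_0)$ is a word of $\pi$, so its double contains disjoint chains realizing $\m$.

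To each of their links we assign an entry of the double of $w'$ equal to its midpoint.
\begin{itemize}
\item A link starting at the entry $\nu^{-1/2}\tau_{i_j}$ of $u$ is sent to $\tau_{i_j}$.
\item Any other link ending at the entry $\nu^{1/2}\widetilde\tau_{i_j}$ of $\widetilde u$ is sent to $\widetilde\tau_{i_j}$.
\item The remaining links lie in the double of $w_0$. By Proposition \ref{cusp}, they can be sent to distinct entries of the support of $\m(\sigma_0)$.
\end{itemize}
This assignment is injective, and the positions of the images do not decrease along a chain. So the images form disjoint chains realizing $\m^\flat$.
\end{proof}

\section{The unramified case}

Fix $n$. In this section $F/\mathbb Q_p$ is unramified, and $p$ exceeds a bound $p_0(n)>2n+1$ large enough for the results of \cite{BKV, DB, Oi} quoted below. Let $\OO$ be the ring of integers, with residue field $\mathbb F_q$. Quadratic spaces have dimension at most $n$ and come with a self-dual lattice. Its stabilizer is $K=K_V$, and $K(\ell)$, $\ell\geq1$, is the kernel of reduction modulo $p^\ell$. The letter $C$ denotes positive constants depending only on $n$.

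\begin{lemma}\label{depth}
Let $\pi$ be an irreducible representation of an unramified symplectic or special orthogonal group of rank at most $n$. Then $\pi$ has depth at most $\ell-1$ if and only if its $L$-parameter does.
\end{lemma}
\begin{proof}
By passing to the cuspidal support, we may assume that $\pi$ is a discrete series. By \cite{Oi}, the depth of a parameter is the largest depth in its packet. By \cite{BKV}, the Bernstein projector to depth at most $\ell-1$ is a stable distribution. It therefore has the same value on the pseudo-coefficients of all members of a packet, which we symmetrize under $O(V)$ in the even orthogonal case. By the Plancherel formula, this value is non-zero exactly for the members of depth at most $\ell-1$.
\end{proof}

\begin{lemma}\label{count}
Let $\m$ be a self-contragredient multisegment of degree $t$. The words for $G(W)$ of depth at most $\ell-1$ which carry $\m$ lie in at most $Cq^{\ell\lfloor(n^*(W)-t)/2\rfloor}$ orbits under unramified twisting.
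\end{lemma}
\begin{proof}
A cuspidal representation of $GL(d,F)$, $d\leq n$, of depth at most $\ell-1$ comes from an admissible pair $(F',\xi)$ of degree $d$, with $\xi$ trivial on $1+p^\ell\OO_{F'}$. There are at most $C$ fields $F'$, hence at most $Cq^{\ell d}$ inertial classes. In the self-contragredient case, $\xi$ is quadratic or trivial on the norms to a subfield of index two. This leaves at most $Cq^{\ell\lfloor d/2\rfloor}$ classes.

By Lemma \ref{depth}, all entries of the double of our word have depth at most $\ell-1$. Removing the support of $\m$ leaves a self-contragredient multiset of degree $n^*(W)-t$. It consists of self-contragredient entries and of contragredient pairs, so the stated bound holds for the inertial classes of its entries. These classes leave at most $C$ possibilities for the inertial classes of the letters and, by Theorem \ref{moe}(i), for the parameter of the last factor. An $L$-packet has at most $C$ members.
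\end{proof}

Choose a standard flag of isotropic subspaces $X_i$, $\dim X_i=i$, adapted to the lattice. Let $N_i$ be the unipotent radical attached to $X_i$, and let $a_i$ be the element of its Levi subgroup which is $p$ on $X_i$ and trivial on the orthogonal factor. Write $e_J$ for averaging over a compact group $J$, and put $T_i=e_{K(\ell)}a_ie_{K(\ell)}$.

\begin{lemma}\label{stab}
Let $Q$ be a polynomial such that $Q(a_i)$ annihilates the unnormalized Jacquet module $I(w)_{N_i}$. Then $T_i^{C\ell}Q(T_i)=0$ on $I(w)^{K(\ell)}$.
\end{lemma}
\begin{proof}
Put $N=N_i$. Let $U$ be the standard maximal unipotent subgroup and $a=\prod_ja_j$. For $U'\subseteq U$ put $U'[r]=U'\cap a^{-r}U(\OO)a^r$. The projection to $I(w)_N$ carries $T_i$ to $a_i$. For a $K(\ell)$-fixed $f$, the vector $a_i^{-s}T_i^sf$ is the average of $f$ over $a_i^{-s}(N\cap K(\ell))a_i^s$. It is thus enough to prove the following.
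\begin{quote}
$(*)$ If $f$ is $K(\ell)$-fixed and $e_{N[r]}f=0$ for large $r$, then $e_{N[C\ell]}f=0$.
\end{quote}

We first consider a cuspidal representation of a Levi subgroup. It is compactly induced from some $(J,\Lambda)$ \cite{BK, St}, and $\Lambda$ has no vector fixed by the intersection of $J$ with a non-trivial unipotent radical. The group $J$ fixes a point of the reduced building. If $g$ moves the base vertex to distance more than $C\ell$ from this point, then $gK(\ell)g^{-1}$ contains such an intersection, so $K(\ell)$-fixed functions vanish at $g$. As in \cite{FLM1}, matrix coefficients between $K(\ell)$-fixed vectors are therefore supported within distance $C\ell$ of the identity, modulo the centre. This gives $(*)$ for every unipotent radical of the Levi subgroup.

In general we restrict to $SO(V)$, so that $f$ lies in a representation induced from a cuspidal representation of a standard parabolic subgroup $P$. Consider the cells $PyU$, with $y$ of minimal length in its coset. Suppose that $f$ vanishes on the cells of length less than $j$. We show that $e_{N[C\ell]}f$ vanishes also on those of length $j$. Since this function is fixed by some $K(C'\ell)$, a bounded number of repetitions then proves $(*)$.

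Let $y=s_1\cdots s_j$ be reduced. Points of $P\backslash PyU$ are represented by $s_1u_1\cdots s_ju_j$, with $u_k$ in a simple root subgroup. Put $r_{j+1}=0$ and $r_k=C(\ell+r_{k+1})$. Suppose that $u_k\notin U[r_k]$, with $k$ maximal. Then $s_ku_k=b\bar u$, with $b$ in the Borel subgroup and $\bar u$ so close to $1$ that its conjugate by $s_{k+1}u_{k+1}\cdots s_ju_j$ lies in $K(\ell)$. The point is then a $K(\ell)$-translate of a point in a shorter cell, and $f$ vanishes there. So on $PyU$ the function $f$ is supported in $PyU[r_0]$, for some $r_0\leq C\ell$.

For $r\geq r_0$, it now suffices to evaluate $e_{N[r]}f$ at $yu$, $u\in U[r_0]$. Write $N=N'N''$, where $N'=N\cap y^{-1}Py$ and $N''$ is generated by the remaining root subgroups. Up to a non-zero factor, the value is the average over $yN'[r]y^{-1}$ of the vector
\[
\int_{N''[r_0]}f(yn''u)\,dn''
\]
of the inducing representation. This vector is independent of $r$ and has level at most $C\ell$. The group $yN'y^{-1}$ acts through a unipotent radical, possibly trivial, of the Levi subgroup. The average vanishes for large $r$, so by the cuspidal case it vanishes for $r=C\ell$.
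\end{proof}

Write $V=W\oplus Fe$, compatibly with the lattices, and put $H=G(W)$. For a standard Levi subgroup $M$ of $H$, let $M^1$ be the subgroup on which all $GL$-determinants are units. Let $\UU$ be a finite-dimensional subspace of a smooth representation $\Pi$ of $H$, and let $w$ be a word on $M$. We denote by $S_w(\UU)$ the $M^1$-span of the image of $\UU$ in the Bernstein component of $r_M(\Pi)$ containing $w$. It is a semisimple $M^1$-module of finite length.

\begin{proposition}\label{deg}
For every irreducible representation $\pi$ of $G(V)$ and every $w$, the length of $S_w(\pi^{K(\ell)})$ is at most $C\ell^C$.
\end{proposition}
\begin{proof}
\emph{Reduction to general position.} By exactness, we may replace $\pi$ by a representation induced from one of its words. This lies in the family $\pi_\chi$ of unramified twists, realized on a fixed space, and $\UU=\pi_\chi^{K(\ell)}$ is independent of $\chi$. The multiplicity of a given $M^1$-module in $S_w(\UU)$ is the dimension of the image of $\sum_j\varphi_j\UU$ in the Jacquet module, for finitely many of its matrix coefficients $\varphi_j\in C_c^\infty(M^1)$. This dimension equals $\min_r\dim e_{N[r]}\sum_j\varphi_j\UU$, where $N$ is the unipotent radical for $M$.

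For each $r$, the last dimension is the rank of a matrix depending algebraically on $\chi$. So the multiplicity is largest outside a countable union of proper subvarieties. We may therefore assume that $\pi$ is irreducible and fully induced from a unitary word, none of whose letters is a real twist of a self-contragredient representation. We also take $w=(\tau_1,\ldots,\tau_m;\sigma_0)$ unitary. Let $w_z$, $z\in(\mathbb C^\times)^m$, be its unramified twists.

\emph{Absence of torsion.} Let $\s$ be the Bernstein component of $H$ containing $I(w)$, with centre $Z$. Let $\EE$ be the component of $r_M(R\pi)$ containing $w$. Apply Lemma \ref{filt}(1) with $d=\sum\deg\tau_i$, and let $\EE_0\subseteq\EE$ come from the bottom piece. A Jacquet module of $\Gamma_d$ is the Gelfand--Graev representation of the Levi subgroup \cite{BH}, so $\EE_0$ is compactly induced from $M^1$. Hence $\EE_0$ is $Z$-torsion-free, and its elements are separated by its maps to the $w_z$, for $z$ in any Zariski dense set.

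Every word of $\EE/\EE_0$ has a letter in a fixed finite set of real twists of the letters of $\pi$ and their contragredients. Choose $\z\in Z$ vanishing exactly on the cuspidal supports with such a letter. By the Nullstellensatz, each element of $\EE$ is carried into $\EE_0$ by a power of $\z$.

The matrix coefficients of $\pi$ restrict to Schwartz functions on $H$, as the estimate for eigenvalues below shows. On each family of tempered representations in $\s$, the function $\z$ is non-zero almost everywhere. Indeed, a letter either varies along the family or belongs to a discrete series of an orthogonal group, in which case it is a real twist of a self-contragredient representation. By the Plancherel formula, $\z$ is injective on $(R\pi)_\s$, and hence on $\EE$. It follows that $\EE$ is torsion-free. When $\z(w_z)\neq0$, every map $\EE_0\to w_z$ extends to $\EE$, so $\EE$ has the same separation property as $\EE_0$. This applies to all words in $\s$, so $(R\pi)_\s$ is torsion-free as well.

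\emph{Degree estimate.} For unitary $z$, consider the integral of Ichino and Ikeda \cite{II},
\[
\alpha_z(v,u,v',u')=\int_H\langle hv,v'\rangle\langle hu,u'\rangle\,dh,\qquad v,v'\in\pi,\quad u,u'\in\widetilde{I(w_z)}.
\]
We realize $\widetilde{I(w_z)}$ on a fixed space, and take $v,v'\in\UU$ and $u,u'$ fixed by $K_W(\ell)$. Choose the flag $X_i$ in $W$. Put $\delta_{W,i}=q^{i(\dim W-1-i)}$, and let $\mathbf T_i=\delta_{W,i}\,T_i\otimes T_i$ act on $\UU\otimes\widetilde{I(w_z)}^{K_W(\ell)}$. The Cartan decomposition of $H$ gives
\[
\alpha_z(v,u,v',u')=\sum_Jc_J\Big\langle\prod_{i\in J}\mathbf T_i(1-\mathbf T_i)^{-1}x,\ x'\Big\rangle .
\]
Here $J$ runs over sets of indices, the $c_J$ are independent of $z$, and $x,x'$ are the $K_W$-averages of $v\otimes u$ and $v'\otimes u'$. The series converge, since the non-zero eigenvalues of $\mathbf T_i$ have absolute value $q^{-i/2}$.

The entries of $\mathbf T_i$ are Laurent polynomials in $z$ of degree at most $C$. By the geometric lemma and Lemma \ref{stab}, $\mathbf T_i^{C\ell}Q_i(z,\mathbf T_i)=0$. Here $Q_i$ is monic of degree at most $C$, and its roots are multiples of monomials of degree at most $C$, of absolute value $q^{-i/2}$ for unitary $z$. Thus $Q_i(z,1)(1-\mathbf T_i)^{-1}$ has degree at most $C\ell$ in $z$. So all the functions $z\mapsto\alpha_z(v,u,v',u')$ lie in one space $\mathcal P$ of rational functions, with $\dim\mathcal P\leq(C\ell)^m$.

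\emph{Conclusion.} We may assume that some $v'\in\UU$ has a non-zero $\s$-component. Suppose that $\alpha_z(v',\cdot,v',\cdot)$ vanishes for all unitary $z$. The other tempered families in $\s$ have smaller dimension, so some non-zero $\z'\in Z$ vanishes on them. By the Plancherel formula, $\langle h\z'v',v'\rangle=0$ for all $h\in H$. Since $\z'v'$ lies in the $H$-span of $v'$, it is zero. This contradicts the absence of torsion.

So for suitable $u'$ and generic unitary $z$, the map $v\mapsto\alpha_z(v,\cdot,v',u')$ is a non-zero element of $\Hom_H(\pi,I(w_z))$. It spans this space by \cite{AGRS}. By Frobenius reciprocity we obtain maps $\EE\to w_z$ which separate the elements of $\EE$. Together they embed $S_w(\UU)$ in $w|_{M^1}\otimes\mathcal P$, and $w|_{M^1}$ has length at most $C$.
\end{proof}

\begin{thrm}\label{local}
Let $\dim V=n$, and let $\pi$ be an irreducible subquotient of a degenerate principal series (\ref{dps}) of $G(V)$ with partition $\lambda$. Then, for all $\ell\geq1$,
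\[
\dim\pi^{K(\ell)}\leq C\ell^Cq^{\ell e(\lambda)}.
\]
\end{thrm}
\begin{proof}
By Lemma \ref{start}, it suffices to prove the bound, with $\lambda=\lambda(\m)$, for every irreducible $\pi$ carrying a self-contragredient multisegment $\m$. We use induction on $n$, the case $n=1$ being trivial.

For a $K_W$-stable subspace $\UU\subseteq\pi^{K(\ell)}$, let $L(\UU)$ be the sum of the lengths of the $S_w(\UU)$, where $w$ runs over the words for $H$ up to unramified twist. We claim that
\begin{equation}\label{step}
\dim\UU\leq L(\UU)\cdot\max_\sigma\dim\sigma^{K_W(\ell)},
\end{equation}
where $\sigma$ runs over the irreducible subquotients of $R\pi$.

Let $\UU\neq0$. Let $\Pi_1$ be its $H$-span and $\Pi_2\subset\Pi_1$ a maximal proper subrepresentation. Put $\sigma=\Pi_1/\Pi_2$ and $\UU'=\UU\cap\Pi_2$, so that $\UU/\UU'$ embeds in $\sigma^{K_W(\ell)}$. Let $w$ be a word of $\sigma$. By the Iwasawa decomposition, the image of $\UU$ generates $r_M(\Pi_1)$. Hence $S_w(\UU)$ has non-zero image in $r_M(\sigma)$, whereas $S_w(\UU')$ has zero image. So $L(\UU')<L(\UU)$, and (\ref{step}) follows by induction on $L(\UU)$.

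Take $\UU=\pi^{K(\ell)}$. If $S_w(\UU)\neq0$, then $w$ has depth at most $\ell-1$, and one of its unramified twists is a word of $R\pi$. By Theorem \ref{inter}, this twist carries $\m^\flat$, which has degree $t_1(\lambda)$. Lemma \ref{count} and Proposition \ref{deg} give
\[
L(\UU)\leq C\ell^Cq^{\ell(\lfloor(n-1)/2\rfloor-\lceil t_1(\lambda)/2\rceil)}.
\]
Every $\sigma$ in (\ref{step}) carries $\m^\flat$, so the inductive assumption applies to it. The exponents add up to $e(\lambda)$, because $\lfloor(n-2)^2/4\rfloor+\lfloor(n-1)/2\rfloor=\lfloor(n-1)^2/4\rfloor$.
\end{proof}

To count parameters we also need a lower bound for generic representations. The test function in its proof is of the kind introduced by Barbasch and Moy \cite{BM}.

\begin{lemma}\label{lower}
Let $G'$ be $Sp(2m)$ or split $SO(2m+1)$, with $1\leq m\leq n$. Let $\chi$ be a generic character of its maximal unipotent subgroup $U$, with conductor $p^\ell\OO$ on each simple root subgroup. If $\pi$ is irreducible, $\chi$-generic and of depth at most $\ell-1$, then $\dim\pi^{K(\ell)}\geq C^{-1}q^{\ell m^2}$.
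\end{lemma}
\begin{proof}
Extend $\chi$ to $J=U(p^{\ell-1}\OO)K(\ell)$, trivially on $K(\ell)$. On the Lie algebra, $\chi$ is given by $p^{-\ell}f$, where $f\in\mathfrak g'(\OO)$ is nilpotent with regular reduction. The local character expansion of $\pi$ is valid on $J$ \cite{DB}. So the multiplicity of $(J,\chi)$ in $\pi$ is
\[
\sum_{\mathfrak o}c_{\mathfrak o}(\pi)\,\mu_{\mathfrak o}\big(p^{-\ell}(f+\mathfrak b(\OO)+p\mathfrak g'(\OO))\big),
\]
where $\mathfrak o$ runs over the nilpotent orbits, with their symplectic measures, and $\mathfrak b$ is the Borel subalgebra. By Kostant's theorem and Hensel's lemma, the nilpotent elements of $f+\mathfrak b(\OO)+p\mathfrak g'(\OO)$ are $K$-conjugate to $f$. They form $q^{m^2}$ orbits of $K(1)$, each of measure $q^{-2m^2}$. Multiplication by $p^{-\ell}$ scales the measure by $q^{\ell m^2}$, and the relevant coefficient $c_{\mathfrak o}(\pi)$ is $1$ \cite{MW1}. The multiplicity is therefore $q^{(\ell-1)m^2}$.

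If $\ell=1$, then $\pi^{K(1)}$ contains a constituent of a Gelfand--Graev representation of $G'(\mathbb F_q)$. Such a constituent has degree at least $C^{-1}q^{m^2}$. If $\ell\geq2$, decompose $\pi^{K(\ell)}$ under $K(\ell-1)/K(\ell)$. The characters in $f+\mathfrak b(\mathbb F_q)$ have total multiplicity $q^{(\ell-1)m^2}$. The $G'(\mathbb F_q)$-orbit of each has at least $C^{-1}q^{2m^2}$ elements, of which $q^{m^2}$ lie in $f+\mathfrak b(\mathbb F_q)$. This gives the bound.
\end{proof}

\section{The global case}

We return to the notation of the introduction. Fix a lattice in $V$. Let $S$ be a finite set of places containing the real ones, those above primes $p\leq p_0(n)$ or ramified in $\kk$, and those where the lattice is not self-dual. We enlarge $S$ so that the ring of $S$-integers is principal. Fix a compact open subgroup $K$ of $G(\mathbb A_f)$, equal to the stabilizer of the lattice outside $S$. For $\n=\prod\mathfrak p_v^{\ell_v}$ prime to $S$, of norm $|\n|$, put $\Gamma(\n)=G(\kk)\cap K(\n)$. Strong approximation for the spin group gives
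\begin{equation}\label{vol}
\vol(\n)\gg_\epsilon|\n|^{g-\epsilon},\qquad g=n(n-1)/2.
\end{equation}
Implied constants do not depend on $\n$. Note that $\prod_{v\mid\n}C\ell_v^C\ll_\epsilon|\n|^\epsilon$.

\begin{lemma}\label{gl}
Let $d\leq n$ and $m=\lfloor d/2\rfloor$. Consider the self-contragredient cuspidal automorphic representations $\tau$ of $GL(d,\mathbb A)$ with a given infinitesimal character and bounded conductor in $S$, of depth at most $\ell_v-1$ at $v\mid\n$, and unramified elsewhere. Their number is $\ll_\epsilon|\n|^{m(m+1)+\epsilon}$.
\end{lemma}
\begin{proof}
There are $\ll|\n|^\epsilon$ possible central characters $\omega$, which settles $d=1$. Fix $\omega$. If $\tau$ is symplectic, it is a generic discrete parameter for $G'=SO(2m+1)$. Otherwise $\tau\otimes\omega$, for odd $d$, or $(\tau\boxplus1)\otimes\omega$, for even $d$, is such a parameter for $G'=Sp(2m)$. Its packet contains a globally generic cuspidal representation $\pi$ for any given Whittaker datum \cite[Section 8.3]{Ar}.

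Using a generator of $\n$, choose the datum with conductor $\mathfrak p_v^{\ell_v}$ at all $v\notin S$. Then $\pi_v$ is spherical for $v\notin S$ prime to $\n$. By Lemmas \ref{depth} and \ref{lower}, $\dim(\pi^S)^{K(\n)}\gg|\n|^{m^2-\epsilon}$. Also, $\pi_S$ lies in a fixed bounded subset of the unitary dual. By the limit multiplicity theorem for split classical groups \cite{FLM2, FL}, the sum of these dimensions over all such $\pi$ is $\ll|\n|^{\dim G'}$. Finally, $\dim G'=2m^2+m$.
\end{proof}

Let $\psi=\boxplus_j\tau_j\boxtimes S_{b_j}$ be a formal sum of degree $2\lfloor n/2\rfloor$, with self-contragredient cuspidal $\tau_j$. Let $\lambda_\psi$ be the partition with $\deg\tau_j$ parts equal to $b_j$ for each $j$. We use the following known facts. For even $n$, representations are taken up to conjugation by $O(V_v)$, and test functions are taken symmetric under it.

\begin{enumerate}[(A)]
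\item $L^2(G(\kk)\backslash G(\mathbb A))$ is the sum of the near equivalence classes $L^2_\psi$ defined by such $\psi$, and
\[
\operatorname{tr}(f\mid L^2_\psi)=\sum_{(H,\psi^H)}c(H,\psi^H)\prod_vf_v^H(\psi^H_v).
\]
Here $H$ is an elliptic endoscopic group, $\psi^H$ maps to $\psi$, and $f_v^H(\psi_v^H)$ is Arthur's stable character evaluated at the transfer of $f_v$. The coefficients and the number of terms are bounded in terms of $n$. This is the stabilized trace formula for the anisotropic group $G$, combined with \cite[Theorem 4.1.2]{Ar}; compare \cite{BC, BMM}.
\item For $v\notin S$, we have $|f_v^H(\psi^H_v)|\leq\sum_{\pi\in\Pi_{\psi_v}}|\operatorname{tr}\pi(f_v)|$ \cite[Theorem 2.2.1]{Ar}. The packet has at most $C$ members, counted with multiplicity, and their parameters agree with $\psi_v$ on inertia \cite{M1, M2}.
\item For $v\notin S$, each member of $\Pi_{\psi_v}$ occurs in a degenerate principal series whose partition dominates $\lambda_\psi$. Indeed, for bounded $\psi_v$ the Aubert involution exchanges the two copies of $SL(2)$ \cite[Lemma 4.4.4]{AGIKMS}. By \cite{M1}, the monodromy of a member of a packet dominates the partition given by the first copy. For unbounded $\psi_v$, the packet is induced from such a packet and twists of Speh representations.
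\item Suppose that $\pi_\infty$ is cohomological and occurs in $L^2_\psi$. Then $\psi$ has the infinitesimal character of $\pi_\infty$. At each real place, $\psi_v$ is an Adams--Johnson parameter, by the purity lemma \cite{Cl}. By (A) and \cite{AJ, AMR, MR}, $\pi_v$ is cohomologically induced, in the good range, from a unitary character of a Levi subgroup
\begin{equation}\label{levi}
\prod_jU(p_j,q_j)\times SO(p_0,q_0).
\end{equation}
The partition $\lambda_\psi$ consists of two parts $p_j+q_j$ for each $j\geq 1$ and, if $n_0=p_0+q_0>0$, of the part $n_0-1$, together with a part $1$ when $n_0$ is even.
\end{enumerate}

For a partition $\lambda$, let $m_b$ be half the multiplicity of the part $b$, rounded down. Put
\[
E(\lambda)=e(\lambda)+\sum_bm_b(m_b+1).
\]

\begin{proposition}\label{mult}
Let $\pi_\infty$ be cohomological, and let $E$ be the largest $E(\lambda_\psi)$ for which $\pi_\infty$ occurs in $L^2_\psi$. Then $m(\pi_\infty,\n)\ll_\epsilon|\n|^{E+\epsilon}$.
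\end{proposition}
\begin{proof}
Only finitely many irreducible representations share the infinitesimal character of $\pi_\infty$. Choose $f_\infty$ with trace $1$ on $\pi_\infty$ and trace $0$ on the others. After shrinking $K$ at $S$, we may use $f=f_\infty\otimes e_{K(\n)}$ in (A). Then $m(\pi_\infty,\n)\leq\sum_\psi\operatorname{tr}(f\mid L^2_\psi)$, where $\psi$ runs over the parameters in the statement.

At $v\in S$, the function $f_v$ is fixed and there are finitely many local endoscopic data. So the factors in (A) are bounded, and at finite places they vanish unless $\psi_v$ has bounded conductor. At $v\notin S$ prime to $\n$, they have absolute value at most $1$ and vanish unless $\psi_v$ is unramified.

At $v\mid\n$, they vanish unless every $\tau_{j,v}$ has depth at most $\ell_v-1$, by (B) and Lemma \ref{depth}. They are at most $C\ell_v^Cq_v^{\ell_ve(\lambda_\psi)}$, by (B), (C) and Theorem \ref{local}, since $e$ is non-increasing for the dominance order.

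Each $\psi$ thus contributes $\ll|\n|^{e(\lambda_\psi)+\epsilon}$. By Lemma \ref{gl} and the superadditivity of $m(m+1)$, the number of contributing $\psi$ with a given partition is $\ll|\n|^{\sum m_b(m_b+1)+\epsilon}$.
\end{proof}

Put
\[
\theta(\lambda)=\max\frac{\sum_ij_i(\lambda_i-j_i)}{j(n-1-j)},
\]
where the maximum is over integers $0\leq j_i\leq\lambda_i/2$ with $j=\sum j_i\geq1$.

\begin{lemma}\label{comb}
Let $n\geq5$, and let $\lambda$ be a partition of $2\lfloor n/2\rfloor$ with largest part $a\geq2$. Suppose that the parts congruent to $n$ modulo $2$ have even multiplicity.
\begin{enumerate}[(1)]
\item If $n-1-2i\geq2$ is a part of $\lambda$, then $E(\lambda)\leq in$.
\item $E(\lambda)\leq(1-\theta(\lambda))g$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $c=n-1-2i$. From $t_k(\lambda)\geq\max(c-k,0)$ we get
\[
e(\lambda)\leq\lfloor(n-1)^2/4\rfloor-\lfloor c^2/4\rfloor=i(n-1-i).
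\]
After one part $c$ is removed, the remaining parts sum to at most $2i+1$. Each of the $\sum m_b$ disjoint pairs of equal parts contributes at least $2$ to this sum. So $\sum m_b\leq i$ and $\sum m_b(m_b+1)\leq i(i+1)$.

(2) Put $r=\lfloor n/2\rfloor$ and $\theta=\theta(\lambda)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\sum j_i(\lambda_i-j_i)\leq a\sum j_i(1-j_i/\lambda_i)\leq aj(1-j/2r).
\end{equation}
Hence $\theta\leq a/(n-1)$ for odd $n$, and $\theta\leq a/(n-2)$ for even $n$.

Suppose that $a$ has multiplicity one. Then (1) applies to $a$ and gives $g-E(\lambda)\geq an/2=ga/(n-1)$. This suffices for odd $n$. For even $n$ there is an odd part $c<a$. If $c=1$, it can be omitted from (\ref{cs}). Otherwise it can be replaced by $c-1$ in the middle term, since $j'(c-j')\leq aj'(1-j'/(c-1))$ for $j'\leq(c-1)/2$. In both cases $\theta\leq a/(n-1)$.

Suppose now that $a$ has multiplicity at least two. Then $\sum_k\lceil t_k(\lambda)/2\rceil\geq a(a-1)/2$. Put $m'=m_a-1$. We have $m_a(m_a+1)\leq2+2m'(2m'+1)$ and $2m'+\sum_{b\neq a}m_b\leq r-a$. So $\sum m_b(m_b+1)\leq2+(r-a)(r-a+1)$, and
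\[
g-E(\lambda)\geq\frac{an}2-2+
\begin{cases}a(n-1-a)/2,&n\text{ odd},\\(a-1)(n-a)/2,&n\text{ even}.\end{cases}
\]
For odd $n$ this suffices, because $n-1\geq2a\geq4$. For even $n$ it suffices when $(a-1)(n-a)\geq4+an/(n-2)$. Since $n\geq\max(2a,6)$, this fails only for $(a,n)=(2,6),(3,6),(2,8)$. The remaining partitions are $(2^2,1^2)$, $(3^2)$, $(2^2,1^4)$ and $(2^4)$. Their triples $(g,E,\theta)$ are $(15,9,\frac13)$, $(15,5,\frac23)$, $(28,19,\frac15)$ and $(28,16,\frac13)$, and each satisfies the inequality.
\end{proof}

\begin{thrm}
For every cohomological irreducible unitary representation $\pi_\infty$ of $G_\infty$ and all $\n$ prime to $S$,
\[
m(\pi_\infty,\n)\ll_\epsilon\vol(\n)^{2/p(\pi_\infty)+\epsilon}.
\]
\end{thrm}
\begin{proof}
If $p(\pi_\infty)=2$, this is the trivial bound for cocompact lattices. Otherwise, let $\pi_\infty$ occur in $L^2_\psi$, and put $\lambda=\lambda_\psi$. By (D) and \cite[Theorem 6.16]{VZ}, $\pi_v$ is a Langlands quotient whose exponent $\mu$ is the dominant conjugate of the half-sum of the positive restricted roots of (\ref{levi}). The absolute values of the non-zero coordinates of $\mu$ therefore form a sub-multiset of the numbers $(\lambda_i+1)/2-s$, $1\leq s\leq\lambda_i/2$. In particular, $\lambda$ has a part larger than $1$.

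The half-sum $\rho_v$ of the positive restricted roots of $G(\kk_v)$ has coordinates $n/2-s$, $s\geq1$. Its first $j$ coordinates sum to $j(n-1-j)/2$, while the $j_i$ largest numbers coming from $\lambda_i$ sum to $j_i(\lambda_i-j_i)/2$. So $\mu\leq\theta(\lambda)\rho_v$ on the positive chamber. There the $K$-finite matrix coefficients of $\pi_v$ are bounded by $e^{\mu-\rho_v}$ times a polynomial. It follows that $2/p(\pi_\infty)\geq1-\theta(\lambda)$. Now apply Proposition \ref{mult}, Lemma \ref{comb}(2) and (\ref{vol}).
\end{proof}

\begin{thrm}
Suppose that $V$ has signature $(d,1)$ at one real place and is definite at the others. Then, for $0\leq i<(d-1)/2$ and all $\n$ prime to $S$,
\[
b_i(\Gamma(\n)\backslash\mathbb H^d)\ll_\epsilon\vol(\n)^{2i/d+\epsilon}.
\]
\end{thrm}
\begin{proof}
By Matsushima's formula, it suffices to bound $m(\pi_\infty,\n)$ for the finitely many $\pi_\infty$ with cohomology in degree $i$. At the indefinite place, the group (\ref{levi}) is the product of a compact group and some $SO(d-2t,1)$. The corresponding representation has cohomology only in degrees $t$ and $d-t$ \cite{VZ}. So $t=i$, and $\lambda_\psi$ has the part $d-2i\geq2$. By Lemma \ref{comb}(1), $E(\lambda_\psi)\leq i(d+1)=2ig/d$. The theorem follows from Proposition \ref{mult} and (\ref{vol}).
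\end{proof}

\end{document}
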